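\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\f}{\mathcal F}
\newcommand{\p}{\mathcal P}
\newcommand{\nl}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\en}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it Step #1.}}

\title[Alternating existence and nonexistence]{Alternating existence and nonexistence for a nonlocal isoperimetric problem on $\R^N$}
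\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimization, at fixed volume, of the perimeter plus a Riesz energy with exponent $\alpha$ in $\R^N$. Bonacini and Cristoferi asked whether there is always a critical mass separating existence from nonexistence of minimizers. We show that the answer is negative. If $\alpha=(1-\theta)N$, with $\theta$ small and $N$ large, minimizers disappear and reappear as the mass grows, and the number of alternations can be made arbitrarily large. The proof rests on dimension-free estimates for minimizers and on a limit functional that compares the deficits in the logarithmic Sobolev and hypercontractive inequalities.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the existence of volume-constrained minimizers of
\begin{equation}\label{F}
\f(E):=\p(E)+\int_E\int_E\frac{\dd x\dd y}{|x-y|^\alpha},\qquad 0<\alpha<N,
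\end{equation}
where $\p(E)$ is the perimeter of $E\subset\R^N$. For $N=3$, $\alpha=1$ this is Gamow's liquid drop model of the nucleus \cite{Gam}. Among sets of given volume, the ball is best for the first term and worst for the second. For large volumes it may pay to break the set into pieces and send them far apart, and then the infimum is not attained.

Balls are the only minimizers for small masses \cite{KM1,KM2,Jul,BC,FFMMM}. For $\alpha\le2$ there are no minimizers of large mass \cite{KM1,KM2,LO,FN}. Minimizers exist up to the mass $m_*$ at which one ball has the energy of two infinitely distant balls of half the volume \cite{FN}. It has been conjectured that they are balls up to $m_*$ and do not exist beyond it \cite{CP,FN,Fra}. Chodosh and Gianocca \cite{CG} proved this in the physical case. Recent preprints establish it for $N=3$ and every $\alpha$ \cite{DL}, for $(N,\alpha)=(2,1)$ \cite{2D}, and for $(N,\alpha)=(4,2)$ \cite{4D}. For screened or truncated kernels, non-spherical minimizers were found in \cite{BMP}.

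A more basic question, which makes no claim about shapes, was raised by Bonacini and Cristoferi in the introduction of \cite{BC}. Is the set of masses without a minimizer a half-line $(m,+\infty)$, for all $N$ and all $\alpha\in(0,N-1)$? They proved that it is when $\alpha$ is close to $0$, and the answer is also positive in all the cases classified since.

We show that the answer is negative, and that the set of masses with a minimizer can have arbitrarily many connected components (Theorem~\ref{main}). Let $m_0$ be the volume of the ball with the least energy per unit volume, and let $\alpha=(1-\theta)N$ with $\theta$ small and $N$ large. There are no minimizers at masses $2m_0,3m_0,\dots$, up to any prescribed multiple (Theorem~\ref{nonex}). On the other hand, minimizers do exist at masses exceeding any prescribed multiple of $m_0$ (Theorem~\ref{ex}). Since $m_*<2m_0$, the conjecture above fails as well, and no bound of the form $Cm_*$ on the mass of minimizers holds uniformly in $N$ and $\alpha$. The mechanism is that drops of volume $m_0$ gain nothing from being joined by a neck, whereas slightly smaller drops do.

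The proof has three parts. First, a second variation argument and a heat flow comparison show that minimizers have no thin necks, uniformly in the dimension. This step is what turns asymptotic information into exact nonexistence. Second, we identify the limit of the energy as $N\to\infty$. It is a functional on Gaussian space, in which the perimeter becomes the deficit in Gross's logarithmic Sobolev inequality and the Riesz term becomes the deficit in Nelson's inequality. Third, we analyze this functional. A monotonicity formula shows that low energy forces the mass to be close to an integer, and tensor products produce clusters that are more tightly bound than all smaller ones.

Several tools are borrowed. We use Gross's differentiation of norms \cite{Gro}, the Bakry--\'Emery calculus \cite{BGL}, Davies's weighted $L^2$ estimates \cite{Dav}, and the identities behind Costa's concavity theorem \cite{Cos}. The passage from high-dimensional spheres to Gaussian space is classical; see \cite{DEFFL} for a recent use. The role of Gaussian mixtures in the logarithmic Sobolev inequality was shown in \cite{ELS}, and the decomposition of almost critical points into Gaussians, in fixed dimension, is studied in \cite{WW}. We prove the dimension-free statement that we need.

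Our argument gives no explicit dimension. It also leaves open whether, for fixed $N\ge4$ and $\alpha>2$, the masses of minimizers are bounded; see \cite{Fra,MPR}.

\smallskip
Section~\ref{s2} contains the statements. In Section~\ref{s3} we derive the consequences of the first and second variation, and in Section~\ref{s4} we exclude thin necks. The Gaussian limit is obtained in Section~\ref{s5} and studied in Section~\ref{s6}. The main results are proved in Section~\ref{s7}, using a one-dimensional computation given in the Appendix.

\section{Statements of the results}\label{s2}

Let $m_0=m_0(N,\alpha)$ be the volume of the ball minimizing $\f(B_r)/|B_r|$, and set
\[
\M(N,\alpha):=\bigl\{m>0:\ \f\text{ has a minimizer among sets of volume }m\,m_0\bigr\}.
\]
By scaling, a positive coefficient in front of the Riesz term would not change $\M$. Throughout the paper $\alpha=(1-\theta)N$, so that $\alpha<N-1$ for large $N$.

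\begin{theorem}[Absence of a critical mass]\label{main}
For every $k\in\N$ there is $\theta_k>0$ such that, if $0<\theta<\theta_k$ and $N\ge N_0(k,\theta)$, then both $\M(N,\alpha)$ and its complement in $(0,\infty)$ have at least $k$ connected components.
\end{theorem}

This follows from the next two results.

\begin{theorem}[Nonexistence near integer masses]\label{nonex}
Let $0<\theta\le1/100$ and let $n\ge2$ be an integer. There is $\e>0$ such that $\M(N,\alpha)\cap(n-\e,n+\e)=\emptyset$ for all large $N$.
\end{theorem}

\begin{theorem}[Existence at large masses]\label{ex}
Let $K\ge2$ be an integer. If $\theta>0$ is small enough, depending on $K$, then $\M(N,\alpha)\cap(K,K^2+1)\ne\emptyset$ for all large $N$.
\end{theorem}

We now fix a normalization. Rescale so that the optimal ball is $B:=B_N$, of radius $N$. Divide the energy, the Lebesgue measure and the surface measure by $\mathcal L^N(B)$. From now on $\mathrm dx$, $|E|$, $\p$ and surface integrals refer to the normalized measures, so that $|B|=\p(B)=1$. Then
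\[
\f(E)=\p(E)+\frac{\nl(E)}{\theta N},\qquad \nl(E):=\int_Ev_E\dd x,\qquad v_E(x):=\int_EJ(x-y)\dd y,
\]
where $J$ is the multiple of $|x|^{-\alpha}$ for which $\nl(B)=1$. We put
\[
q:=\frac{1+\theta}2,\qquad \rho:=\frac{1-\theta}{1+\theta}=:e^{-2S},\qquad
\en_N(E):=N\bigl(\p(E)-|E|\bigr)+\frac{\nl(E)-|E|}{\theta}.
\]
At fixed volume, minimizing $\f$ is the same as minimizing $\en_N$. The isoperimetric inequality, Riesz's rearrangement inequality and the positive definiteness of $J$ \cite{LL} give
\begin{equation}\label{basic}
\p(E)\ge|E|^{1-1/N},\qquad\nl(E)\le|E|^{1+\theta},\qquad|\nl(E)^{1/2}-\nl(F)^{1/2}|\le|E\triangle F|^q.
\end{equation}

We use two known facts about minimizers. First, a minimizer $E$ is a bounded quasi-minimizer of the perimeter, $\partial^*E$ is of class $C^3$, the singular set has dimension at most $N-8$, and
\begin{equation}\label{EL}
H_{\partial E}+\frac{2v_E}{\theta N}=\lambda\quad\text{on }\partial^*E,\qquad
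\lambda|E|=\Bigl(1-\frac1N\Bigr)\p(E)+\frac{1+\theta}{\theta N}\nl(E).
\end{equation}
See \cite[Theorem 2.7]{BC}; the value of $\lambda$ is found by dilating $E$. We take $E$ closed, with $\partial E=\overline{\partial^*E}$. Second, for every $m>0$ there is a \emph{generalized minimizer} \cite[Proposition 1.2]{NP}. This is a finite family $(E_i)$ that minimizes $\sum\f(E_i)$ among all finite families with $\sum|E_i|=m$. Each $E_i$ is a minimizer for its own volume.

Let $\gamma$ be the standard Gaussian measure on $\R^k$, let $L:=\Delta-X\cdot\nabla$, and let $U_s:=e^{sL}$. Denote by $\G$ the class of functions $G=e^h$ on $\R^k$, with $k$ arbitrary, such that $h$ is smooth and bounded together with all its derivatives. For $G\in\G$ set
\[
\en(G):=\int\Bigl(\frac{|\nabla G|^2}{2G}-G\log G\Bigr)\dd\gamma+\frac1\theta\int\bigl(G^q\,U_{2S}G^q-G\bigr)\dd\gamma .
\]
We call $\int G\dd\gamma$ the mass of $G$.

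\begin{theorem}[Gaussian limit]\label{limit}
Let $0<\theta\le1/100$.
\begin{enumerate}
\item[(i)] For every $G\in\G$ there are sets $E_N\subset\R^N$ with $|E_N|=\int G\dd\gamma$ and $\en_N(E_N)\to\en(G)$.
\item[(ii)] Let $E_N\subset\R^N$ be minimizers, along a sequence $N\to\infty$, with volumes in a compact subset of $(0,\infty)$. Then there are $G_N\in\G$ such that
\[
\int G_N\dd\gamma=|E_N|+o(1),\qquad\en(G_N)\le\en_N(E_N)+o(1),\qquad\sup_N\int G_N\log_+G_N\dd\gamma<\infty .
\]
\end{enumerate}
\end{theorem}

We write $P_t:=e^{t\Delta}$, $\Gamma_t$ for its kernel with respect to $\mathrm dx$, and $\Phi$ for the normal distribution function. We shall use the following dimension-free facts \cite{BGL,Led}. If $0<\vp<1$ is Lipschitz, then
\begin{equation}\label{gauss}
|\nabla\Phi^{-1}(P_s\vp)|\le(2s)^{-1/2},\qquad P_s(\vp^2)-(P_s\vp)^2\le C\sqrt s\,P_s|\nabla\vp| .
\end{equation}

\section{First and second variation}\label{s3}

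In Sections~\ref{s3}--\ref{s5} we fix $\theta\le1/100$ and $K\ge1$. The set $E$ is a minimizer with $m:=|E|\in[1/K,K]$, and $N$ is large. Positive constants $c,C$, and those implicit in $\asymp$, may depend on $\theta$ and $K$, but never on $N$ or $E$. We write $v:=v_E$ and $d:=\operatorname{dist}(\cdot,E)$.

\begin{lemma}\label{dist}
There is $R\in[N-C,N]$ such that $r_E:=R+d$ satisfies
\begin{gather}
\Delta d\le(N-1)/r_E\quad\text{in the sense of distributions in }\R^N\setminus E,\label{lap}\\
\int_{\{0<d\le l\}}\vp\dd x\le\int_{\partial^*E}\int_0^l\vp(y+t\nu_E)\Bigl(1+\frac tR\Bigr)^{N-1}\dd t\qquad(\vp\ge0,\ l>0),\label{HK}\\
|\{r_E\le r\}|\le C|B_r|,\qquad\int|\nabla u|^2\ge\Bigl(1-\frac CN\Bigr)\frac{N^2}4\int\frac{u^2}{r_E^2}\qquad(r>0,\ u\in H^1(\R^N)).\label{hardy}
\end{gather}
\end{lemma}

\begin{proof}
Comparison with a ball gives $\p(E)\le m+C/N$. By \eqref{EL}, $H_{\partial E}\le\lambda\le1+C/N$. Choose $R$ with $\lambda\le(N-1)/R$. At a point of $E$ nearest to an exterior point, every tangent cone lies in a half-space, so the point belongs to $\partial^*E$. Thus \eqref{lap} and \eqref{HK} are the usual Laplacian and Heintze--Karcher comparisons \cite{HK}. Taking $\vp=1$ gives the volume bound, since $(N/R)^N\le C$. Hence the decreasing rearrangement of $r_E^{-2}$ is at most $C^{2/N}|x|^{-2}$. The last inequality now follows from those of Hardy--Littlewood, P\'olya--Szeg\H o and Hardy.
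\end{proof}

\begin{lemma}\label{cacc}
For every Lipschitz function $\vp\ge0$,
\[
\int_{\partial^*E}\vp+\frac1N\int_E\vp v\le C\int_E(\vp+|\nabla\vp|).
\]
\end{lemma}

\begin{proof}
Let $A:=E\cap\{\vp>t\}$. Dilating $E\setminus A$ to volume $m$ and using minimality, we get $\f(E\setminus A)\ge(1-|A|/m)^2\f(E)\ge\f(E)-C|A|$. Moreover $\nl(E)-\nl(E\setminus A)\ge\int_Av$. Hence, for a.e.\ $t$,
\[
\p(E;\{\vp>t\})+\frac1{\theta N}\int_Av\le C|A|+\p(\{\vp>t\};E).
\]
Integrate in $t$ and use the coarea formula.
\end{proof}

Let $\widetilde J$ be the multiple of $|x|^{-\alpha-2}$ with $\int_B\int_B\widetilde J(x-y)=1$. By rearrangement,
\begin{equation}\label{riesz}
\int_A\int_A\widetilde J(x-y)\le|A|^{1+\theta-2/N}.
\end{equation}
For $A\subset E$ we measure the interaction across the cut by
\[
\I(A):=\int_A\int_{E\setminus A}\widetilde J(x-y)\dd x\dd y .
\]
The second variation bounds it by the volume of a wide layer around the cut.

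\begin{lemma}\label{secvar}
If $\psi$ is smooth and $|\nabla\psi|\le C/\sqrt N$, then $\I(E\cap\{\psi>0\})\le C'|E\cap\{|\psi|<2\}|$.
\end{lemma}

\begin{proof}
Let $f:=\eta(\psi)$, where $\eta$ is smooth and nondecreasing, $\eta(0)=1/2$, $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[1,\infty)$. Write $[f]:=f(x)-f(y)$ and
\[
Q:=\int_E\int_E[f]^2\,\frac{|\nabla J|^2}J(x-y)\ \ge\ c\int_E\int_E[f]^2\widetilde J(x-y).
\]
The inequality holds because $|\nabla J|^2/J=\alpha^2J/|x|^2$ is a multiple of $\widetilde J$ whose integral over $B\times B$ is at least $\alpha^2/4N^2$.

Deform $E$ by $x\mapsto x+tf(x)e_i$, and denote derivatives at $t=0$ by primes. The volume $V_i$ is affine in $t$, with $V_i'=\int_E\partial_if$. A change of variables gives
\begin{gather*}
\sum_i\p_i''=\int_{\partial^*E}|\nabla_\tau f|^2,\qquad
\nl_i'=2\int_Ev\,\partial_if+\int_E\int_E[f]\,\partial_iJ,\\
\sum_i\nl_i''=\int_E\int_E\bigl([f]^2\Delta J+4[f]\nabla f(x)\cdot\nabla J+2\nabla f(x)\cdot\nabla f(y)J\bigr).
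\end{gather*}
Here $\Delta J=-\frac{\theta N-2}\alpha|\nabla J|^2/J$. By the Cauchy--Schwarz inequality,
\[
\sum_i\nl_i''\le-\frac\theta4Q+C\int_E|\nabla f|^2v,\qquad\sum_i(\nl_i')^2\le CQ+C\int_E|\nabla f|^2v .
\]
Restoring the volume by a dilation, we see that $(m/V_i)^{1-1/N}\p_i+(m/V_i)^{1+\theta}\nl_i/(\theta N)$ has a minimum at $t=0$. The first order condition is $\p_i'+\nl_i'/(\theta N)=\lambda V_i'$. Using it in the second order condition we obtain
\[
0\le\p_i''+\frac{\nl_i''}{\theta N}+C(V_i')^2+\frac C{N^2}(\nl_i')^2 .
\]
Sum over $i$ and apply Lemma~\ref{cacc} with $\vp=(2-|\psi|)_+$. With $A_0:=E\cap\{|\psi|<2\}$, this gives
\[
Q\le CN\Bigl(\int_{\partial^*E}|\nabla f|^2+\int_E|\nabla f|^2\Bigl(1+\frac vN\Bigr)\Bigr)\le C|A_0| .
\]
Finally, if $x,y\in E$ and $\psi(x)>0\ge\psi(y)$, then either $[f]\ge1/2$ or $x,y\in A_0$. We conclude by \eqref{riesz}.
\end{proof}

\section{Absence of thin necks}\label{s4}

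The aim of this section is the following estimate.

\begin{proposition}\label{neck}
$\I(A)\ge c\min\{|A|,|E\setminus A|\}$ for every measurable $A\subset E$.
\end{proposition}

The idea is that the Brownian bridges representing the kernel pass far outside $E$, where a neck is much wider than it is in $E$. A thin neck would therefore contradict Lemma~\ref{secvar}.

\subsection{The heat flow of the ball}
Write $P_t\chi_B(x)=w_t(|x|)$ and $Z_t:=\int_BP_t\chi_B$. The function $w_t$ is nonincreasing and log-concave, and $w_te^{r^2/4t}$ is log-convex. If $cN\le t\le N/4$, then $w_t(0)\ge1/2$, while $w_t(R)\le e^{-cN}$ by Gaussian concentration. Hence, for these $t$,
\begin{equation}\label{wt}
-\frac1{2t}\le(\log w_t)''\le0,\qquad -C\le(\log w_t)'\le-c\quad\text{on }[R,2N].
\end{equation}

Let $h(r)$ be $r^{N-1}$ times a product of one or two powers $w_t^p$, with $t\asymp N$ and $1\le p\le C$. Its maximum point satisfies $\hat r\asymp N$. Moreover $(\log h)''\le-(N-1)/r^2$ everywhere, and $(\log h)''\ge-C/N$ for $r\asymp N$. Therefore
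\begin{equation}\label{bell}
\int_0^\infty h\asymp\sqrt N\,h(\hat r),\qquad h\asymp h(\hat r)\quad\text{for }|r-\hat r|\le C\sqrt N,
\end{equation}
and the probability density proportional to $h$ has mean $\hat r+O(\sqrt N)$ and variance $O(N)$.

\begin{lemma}\label{ball}
We have $\widetilde J=\int Z_t^{-1}\Gamma_t\dd\pi(t)$ for a probability measure $\pi$ with $\pi([\theta N,4\theta N])\to1$. Moreover, let $t\in[\theta N,4\theta N]$, $t_1\in[t/3,2t/3]$, $t_2:=t-t_1$, and let $\hat r$ be the maximum point of $r^{N-1}w_{t_1}w_{t_2}$. Then
\[
s:=\frac{\hat r^2-N^2}{2N}\in\Bigl[\frac{\theta^2N}{25},\,3\theta^2N\Bigr].
\]
\end{lemma}

\begin{proof}
Let $(x,y)\in B\times B$ be random, with density proportional to $\widetilde J(x-y)$ or to $\Gamma_t(x-y)$, and put $b:=|x-y|^2/4N^2$. Given $x-y$, the point $x$ is uniform in a lens of volume $(1-b)^{N/2}e^{o(N)}$. By Laplace's method $b$ concentrates, and $|x|/N,|y|/N\to1$ in probability.

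For the kernel $\widetilde J$, the limit of $b$ maximizes $b^\theta(1-b)$ and equals $\theta/(1+\theta)$. We have $\widetilde J=\mathrm{const}\int t^{\theta N/2-2}\Gamma_t\dd t$, which defines $\pi$. Given $x,y$, the variable $|x-y|^2/4t$ has a Gamma law of parameter $\alpha/2+1$. Thus $t/N\to2\theta/(1-\theta^2)$ in probability.

For the kernel $\Gamma_t$, $b$ concentrates at the solution of $t/N=2b(1-b)/(1-2b)$ in $(0,1/2)$, which lies in $[\theta/3,2\theta]$. Put $u:=t_1/t$. Then $w_{t_1}w_{t_2}/Z_t$ is the density of $Y=(1-u)x+uy+\sqrt{2tu(1-u)}\,X$, with $X$ an independent standard Gaussian vector. In probability,
\[
\frac{|Y|^2}{N^2}=1+u(1-u)\Bigl(\frac{2t}N-4b\Bigr)+o(1)=1+\frac{4u(1-u)b^2}{1-2b}+o(1).
\]
Since $|Y|=\hat r+O(\sqrt N)$ in probability, the claim follows.
\end{proof}

\subsection{Comparison with the ball}

\begin{lemma}\label{comp}
For $cN\le\tau\le N/4$,
\begin{equation}\label{G1}
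P_\tau\chi_E\ge c\min\Bigl\{1,\frac{1+d}N\Bigr\}e^{-Cd/N}w_\tau(r_E)\qquad\text{in }\R^N .
\end{equation}
With the notation of Lemma~\ref{ball}, let $k(r):=w_{t_1}(\max\{r,\hat r\})\chi_{\{r\le\hat r+\sqrt N\}}$. Then
\begin{equation}\label{G2}
P_\tau\chi_E\ge c\,w_\tau(\max\{r_E,\hat r\})\quad\text{in }\{r_E\le2N\},\qquad P_{t_2}[k(r_E)]\ge cZ_t\quad\text{in }E .
\end{equation}
\end{lemma}

\begin{proof}
\step1 The transition density of the radial part of the heat flow is
\[
p_\tau(r,r')=\Bigl(\frac{r'}r\Bigr)^{\frac{N-1}2}\frac{e^{-(r-r')^2/4\tau}}{\sqrt{4\pi\tau}}\;
\EE\Bigl[\exp\Bigl(-\int_0^\tau\frac{(N-1)(N-3)}{4\beta^2}\Bigr);\ \beta>0\Bigr],
\]
where $\beta$ is a one-dimensional Brownian bridge from $r$ to $r'$, for the generator $\partial^2$. The functional under the expectation is increasing in the path. This has two consequences.

First, $\partial_{r'}\log p_\tau\ge1/3$ for $r'\le N$ and $r\ge R$, so that $w_\tau(r)\le3p_\tau(r,N)$. Writing $p_\tau$ as a spherical mean of Gaussians, we also have $|\nabla\log p_\tau|\le Cr/N$ for $r\ge R$, $|r'-N|\le C$. Hence
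\begin{equation}\label{shell}
p_\tau(r'',r')\ge ce^{-Cr/N}w_\tau(r)\qquad\text{for }r\ge R,\ r''\in[r,r+1],\ r'\in[R+1,R+2].
\end{equation}
Second, increasing functionals of a Gaussian process with nonnegative covariances are positively correlated \cite{Pitt}. Since $\beta$ stays above $R$ with probability $1-e^{-(r-R)(r'-R)/\tau}$, the density of the process killed at $R$ is at least this factor times $p_\tau$.

\step2 Let $\kappa\ge0$ be bounded and nonincreasing on $[R,\infty)$. Let $u$ solve the radial heat equation for $r>R$, with $u_r(\cdot,R)=0$ and initial datum $\kappa$. Then $u_r\le0$, and $u_\tau(\cdot,R)=u_{rr}(\cdot,R)\le0$. By \eqref{lap}, $u(\tau,r_E)$ is a subsolution of the heat equation in all of $\R^N$. There is no contribution from $\partial E$, because $u_r$ vanishes there. Since $u$ dominates the Dirichlet solution, Step 1 gives
\begin{equation}\label{sub}
P_\tau[\kappa(r_E)](Y)\ge\int_R^\infty\bigl(1-e^{-(r-R)(r'-R)/\tau}\bigr)p_\tau(r,r')\kappa(r')\dd r'\qquad\text{whenever }r\ge r_E(Y).
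\end{equation}

\step3 Take $\kappa=\chi_{[R,R+2]}$ and $r=r_E(Y)+1$. By \eqref{shell}, inequality \eqref{G1} holds with $\{d\le2\}$ in place of $E$ on the left. To return to $E$, put $d_0:=d(Y)$ and $\vp(y):=\Gamma_\tau(\min\{|Y-y|,d_0+3N\})$, viewing $\Gamma_\tau$ as a function of the radius. Then $|\nabla\vp|\le C(1+d_0/N)\vp$. By \eqref{HK} and Lemma~\ref{cacc},
\[
P_\tau\chi_{\{d\le2\}}(Y)\le Ce^{Cd_0/N}\int_E\vp\le Ce^{Cd_0/N}\bigl(P_\tau\chi_E(Y)+m\Gamma_\tau(d_0+3N)\bigr).
\]
The last term can be absorbed, because
\[
\Gamma_\tau(d_0+3N)\le e^{-c(N+d_0)}\Gamma_\tau(d_0+2N)\le e^{-c(N+d_0)}w_\tau(r_E(Y)).
\]
This proves \eqref{G1}.

The first inequality in \eqref{G2} follows from \eqref{G1}, since $\hat r-R\ge cN$ and, by \eqref{wt}, $w_\tau(r)\ge e^{cN}w_\tau(\hat r)$ for $r\le(R+\hat r)/2$. For the second, use \eqref{sub} with $\kappa=k$ and $r=R+1$, keeping only $r'\in[\hat r,\hat r+\sqrt N]$. There, by \eqref{shell},
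\[
p_{t_2}(r,r')=(r'/r)^{N-1}p_{t_2}(r',r)\ge c(r'/N)^{N-1}w_{t_2}(r').
\]
We conclude by \eqref{bell}, as $Z_t=\int_0^\infty w_{t_1}w_{t_2}(r/N)^{N-1}\dd r$.
\end{proof}

\subsection{Proof of Proposition~\ref{neck}}
Let $h$ be the infimum of $\I(A)/|A|$ over $A\subset E$ with $0<|A|\le m/2$. It is positive, because $E$ is bounded. We assume that $h$ is smaller than a suitable constant and reach a contradiction. Choose $A$ with $I:=\I(A)\le2h|A|$.

\step1 By \eqref{G2}, $P_t\chi_E\ge cZ_t$ in $E$ for $t\in[\theta N,4\theta N]$. Lemma~\ref{ball} and \eqref{riesz} give $I\ge c|A|-|A|^{1+\theta-2/N}$. Hence $|A|\ge c$.

\step2 By Lemma~\ref{ball} there is $t\in[\theta N,4\theta N]$ with
\begin{equation}\label{cross}
\int_AP_t\chi_{E\setminus A}\le2IZ_t .
\end{equation}
For $t_1\in(0,t)$ and $t_2=t-t_1$ put
\[
f:=P_{t_1}\chi_E,\qquad\vp:=P_{t_1}\chi_A/f,\qquad\varpi:=Z_t^{-1}f\,P_{t_2}\chi_E .
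\]
We have $(\partial_{t_1}-\Delta)[f\vp(1-\vp)]=2f|\nabla\vp|^2$. Thus $\int\varpi\,\vp(1-\vp)$ has derivative $2\int\varpi|\nabla\vp|^2$ with respect to $t_1$, and by \eqref{cross} its limit at $t_1=t$ is at most $4I$. We can therefore fix $t_1\in[t/3,2t/3]$ such that
\begin{equation}\label{dir}
\int\varpi\,u_0^2\le CI,\qquad u_0:=\vp(1-\vp)+\sqrt N|\nabla\vp| .
\end{equation}
Let $\hat r,s,k$ be as in Lemmas~\ref{ball} and \ref{comp}, and let $\Omega:=\sqrt N(\hat r/N)^{N-1}$. By \eqref{bell}, $Z_t\asymp\Omega\,w_{t_1}(\hat r)w_{t_2}(\hat r)$.

\step3 We carry \eqref{dir} from the distance $\hat r-R$ back to a neighbourhood of $E$. Define
\[
W_{\sigma,a}(r):=\frac{\mathcal L^N(B)}{(2\pi\sigma^2)^{N/2}}\exp\Bigl(-\frac{r^2+a(r-\sigma\sqrt N)^2}{2\sigma^2}\Bigr).
\]
Let $\sigma_0:=\hat r/\sqrt N$, so that $\sigma_0^2=N+2s$, and let $a_0:=10/\theta$. By Stirling's formula $W_{\sigma_0,a_0}(\hat r)\asymp1/\Omega$, and $\log W_{\sigma_0,a_0}$ is a quadratic with slope $-N/\hat r$ at $\hat r$ and second derivative at most $-5/(\theta N)$. On the other hand, $\log(w_{t_1}w_{t_2})$ has slope $-(N-1)/\hat r$ at $\hat r$ and second derivative at least $-3/(\theta N)$. The margin $\exp((r-\hat r)^2/\theta N)$ absorbs the difference of the slopes and the prefactors in \eqref{G1}. So $\varpi\ge cW_{\sigma_0,a_0}(r_E)$ in $\R^N$.

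For $\tau\in[0,s]$ let $\sigma^2:=\sigma_0^2-2\tau$, and let $a$ solve $a'=a^2/\sigma^2$, $a(0)=a_0$. Since $s\le3\theta^2N$, we have $a\le2a_0$. A direct computation gives, for $W=W_{\sigma,a}$,
\[
\tfrac12(\partial_r\log W)^2+\partial_\tau\log W=\frac N{\sigma^2}-\frac{r^2}{2\sigma^4}.
\]
Evaluate $W$ at $r_E$ and put $u:=P_\tau u_0$. By $|\nabla r_E|\le1$ and \eqref{hardy},
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\int Wu^2
&=-2\int|\nabla(\sqrt Wu)|^2+\int Wu^2\bigl(\tfrac12|\nabla\log W|^2+\partial_\tau\log W\bigr)\\
&\le\int Wu^2\Bigl(\frac N{\sigma^2}-\frac{r_E^2}{2\sigma^4}-\Bigl(1-\frac CN\Bigr)\frac{N^2}{2r_E^2}\Bigr)\le\frac CN\int Wu^2 .
\end{align*}
Hence $\int W_{\sqrt N,a(s)}(r_E)(P_su_0)^2\le CI$.

Let $\psi:=\Phi^{-1}(P_s\vp)$. By \eqref{gauss}, $|\nabla\psi|\le C/\sqrt N$ and $\Phi(\psi)(1-\Phi(\psi))\le CP_su_0$. Put $g:=W_{\sqrt N,0}(r_E)$. On $\{d\le4\sqrt N\}$ we have $g\asymp W_{\sqrt N,a(s)}(r_E)\asymp N^{-1/2}e^{-d}$. Thus, for every fixed $l$,
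\begin{equation}\label{layer}
\int_{\{|\psi|\le l,\ d\le4\sqrt N\}}g\le C_lI .
\end{equation}

\step4 We claim that $A_l:=E\cap\{|\psi|\le l\}$ satisfies
\begin{equation}\label{gain}
|A_l|\le C_lI\Bigl(\frac1{\log(1/I)}+e^{-\sqrt N}\Bigr)
\end{equation}
if $I$ is small, depending on $l$. Let $\zeta$ be Lipschitz with compact support outside $E$. Apply the Euclidean logarithmic Sobolev inequality \cite[Theorem 8.14]{LL} to $\sqrt g\,\zeta$ and integrate by parts, using $\Delta(r_E^2/2)\le N$. Just as for the Gaussian weight, the result is
\[
\int g\zeta^2\log\frac{\zeta^2}{\int g\zeta^2}\le2N\int g|\nabla\zeta|^2 .
\]
By Jensen's inequality, the left side is at least $\log\bigl(1/\int_{\operatorname{spt}\zeta}g\bigr)\int g\zeta^2$. Take for $\zeta$ the product of a cutoff in $\psi$ and a cutoff in $d/\sqrt N$. From \eqref{layer} we obtain, for every fixed $l'$,
\begin{equation}\label{layer2}
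\int_{\{|\psi|\le l',\ \sqrt N\le d\le3\sqrt N\}}g\le\frac{C_{l'}I}{\log(1/I)} .
\end{equation}
For $r\in[2\sqrt N,3\sqrt N]$ we have $A_l+B_r\subset\{|\psi|\le l',\,d\le r\}$ with $l'=l+C$. By the Brunn--Minkowski inequality, $|A_l+B_r|\ge c\,e^r|A_l|$. Multiplying by $e^{-r}$ and averaging in $r$,
\[
|A_l|\le\frac C{\sqrt N}\int_{\{|\psi|\le l',\ d\le3\sqrt N\}}e^{-\max\{d,2\sqrt N\}} .
\]
Now \eqref{gain} follows from \eqref{layer2} where $d\ge\sqrt N$, and from \eqref{layer} where $d<\sqrt N$.

\step5 We claim that
\begin{equation}\label{nontriv}
\int_E\Phi(\psi)\ge c,\qquad\int_E(1-\Phi(\psi))\ge c .
\end{equation}
By \eqref{G2}, $\int k(r_E)P_{t_2}\chi_A\ge c|A|Z_t$ and $k(r_E)(1-\vp)\le CP_{t_1}\chi_{E\setminus A}$. Using \eqref{cross} and Step 1, we get $\int k(r_E)\vp\,P_{t_2}\chi_A\ge cZ_t$.

By \eqref{wt} and the definition of $\hat r$, there are conjugate exponents $p,p'\in(1,C]$ such that $r^{N-1}w_{t_1}^p$ and $r^{N-1}w_{t_2}^{p'}$ are both maximal at $\hat r$. Split $E$ into boundedly many sets of volume at most one. Riesz's inequality and \eqref{bell} then give $\|P_{t_2}\chi_A\|_{p'}\le C\Omega^{1/p'}w_{t_2}(\hat r)$. By H\"older's inequality,
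\[
\int\bigl(k(r_E)/k(\hat r)\bigr)^p\vp\ge c\,\Omega .
\]
The probability density $(r/N)^{N-1}w_s(r)$ has second moment $\hat r^2+O(N)$, so its maximum point is $\hat r+O(\sqrt N)$. By \eqref{bell} and the log-concavity of $w_{t_1}$,
\[
\Omega\,w_s(r)\ge c\,e^{-(N-1)(r-\hat r)/\hat r}\ge c\bigl(k(r)/k(\hat r)\bigr)^p\qquad\text{for }\hat r\le r\le\hat r+\sqrt N .
\]
With \eqref{G2}, this gives $\Omega P_s\chi_E\ge c(k(r_E)/k(\hat r))^p$ everywhere. Hence $\int_EP_s\vp=\int\vp P_s\chi_E\ge c$. Exchanging $A$ and $E\setminus A$ completes the proof of \eqref{nontriv}.

\step6 By \eqref{nontriv} there is a constant $l\ge2$ such that $E\cap\{\psi\ge-l\}$ and $E\cap\{\psi\le l\}$ have volume at least $c$. By \eqref{gain}, both $A':=E\cap\{\psi>0\}$ and $E\setminus A'$ have volume at least $c/2$. Since $I\le Kh$, Lemma~\ref{secvar} and \eqref{gain} yield
\[
ch\le\I(A')\le Ch\Bigl(\frac1{\log(1/Kh)}+e^{-\sqrt N}\Bigr).
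\]
This is impossible if $h$ is small and $N$ is large.\qed

\section{The Gaussian limit}\label{s5}

We first show that the second moment of a minimizer is that of the ball, up to a relative error $O(1/N)$.

\begin{proposition}\label{moment}
If $E$ has barycenter $0$, then $\int_E|x|^2\le(N^2+CN)m$.
\end{proposition}

\begin{proof}
Let $x$ be uniform in $E$ and let $Y:=x+\sqrt{2s}\,X$, with $X$ an independent standard Gaussian vector and $s\in[N,2N]$. Let $\mu_s$ be the Lebesgue density of $Y$, and $\sigma^2:=N+2s$.

\step1 We prove the Poincar\'e inequality
\begin{equation}\label{poinc}
\Var F(Y)\le CN\,\EE|\nabla F(Y)|^2 .
\end{equation}
The operator $T\vp:=P_s[P_s(\vp\chi_E)/P_s\chi_E]$ is a symmetric Markov operator on $L^2(E)$. Given $A\subset E$ with $0<|A|\le m/2$, put
\[
I:=\int_{E\setminus A}T\chi_A=\int_A(1-T\chi_A),\qquad\psi:=\Phi^{-1}(T\chi_A),\qquad A':=E\cap\{\psi>0\}.
\]
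Then $|A\triangle A'|+|E\cap\{|\psi|<2\}|\le CI$. By \eqref{gauss}, Lemma~\ref{secvar} and Proposition~\ref{neck}, $c(|A|-CI)\le\I(A')\le CI$. Thus $I\ge c|A|$, and $T$ has a spectral gap at least $c$ by Cheeger's inequality for Markov operators \cite{LS}.

Since $T$ is the composition of conditioning on $Y$ and conditioning on $x$, this means $\Var\EE[F(Y)|x]\le(1-c)\Var F(Y)$. Hence $c\Var F(Y)\le\EE\Var(F(Y)|x)$, and \eqref{poinc} follows from the Gaussian Poincar\'e inequality.

\step2 We claim that $D(s):=\frac N2\log(2\pi e\sigma^2)+\int\mu_s\log\mu_s\dd\mathcal L^N$ is bounded.

The function $\Psi(r):=r^2+2R^Nr^{2-N}/(N-2)$ is increasing on $[R,\infty)$, has $\Psi'(R)=0$, and has radial Laplacian $2N$. By \eqref{lap}, $\Delta\Psi(r_E)\le2N$ in $\R^N$. Therefore $\EE\,r_E(Y)^2\le\Psi(R)+2Ns\le N\sigma^2+CN$. By \eqref{hardy}, $\int e^{-r_E^2/2\sigma^2}\dd\mathcal L^N\le C(2\pi\sigma^2)^{N/2}$. Gibbs's inequality gives $D\ge-C$.

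Replacing $E$ by the ball of the same volume does not increase the entropy of $Y$ \cite{WM}. For that ball, $\EE|Y|^2=N\sigma^2+O(N)$. As in \eqref{bell}, $|Y|$ has a log-concave density bounded by $C/\sqrt N$ and variance $O(N)$. So $|Y|$ has entropy at least $\frac12\log N-C$, and $\EE\log|Y|\ge\frac12\log(N\sigma^2)-C/N$. Polar coordinates and Stirling's formula give $D\le C$.

\step3 Let $\mathcal J:=\EE|\nabla\log\mu_s(Y)|^2$ and $z:=\mathrm{id}+\sigma^2\nabla\log\mu_s$. The standard identities along the heat flow \cite{Cos,BGL} are $D'=N/\sigma^2-\mathcal J$ and $\mathcal J'=-2\EE|\nabla^2\log\mu_s(Y)|^2$. They give
\[
\sigma^{-4}\EE|\nabla z(Y)|^2=\tfrac12D''+2\sigma^{-2}D' .
\]
Integrate against a smooth bump function of $s/N$ supported in $(1,2)$, and move the derivatives onto the bump. By Step 2, there is $s$ with $\EE|\nabla z(Y)|^2\le C$. Since $\EE z(Y)=0$, \eqref{poinc} gives
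\[
CN\ge\EE|z(Y)|^2=\EE|Y|^2-2N\sigma^2+\sigma^4\mathcal J .
\]
By Stam's inequality, $\mathcal J\ge N\sigma^{-2}e^{2D/N}$. Hence $\EE|Y|^2\le N\sigma^2+CN$, which is the assertion.
\end{proof}

Let $\mathrm d\omega$ be the uniform probability on the unit sphere $\mathbb S$. For $g\ge0$ on $\mathbb S$, the set $F_g:=\{r\omega:r<Ng(\omega)^{1/N}\}$ has volume $\int g\dd\omega$.

\begin{lemma}\label{star}
Let $\Pi_N$ be $O(N)$-invariant probability measures on $\mathbb S\times\mathbb S$ under which $\omega\cdot\omega'\to\rho$ in probability. For fixed $M$, uniformly in $0\le g\le M$,
\[
\nl(F_g)=\int g(\omega)^qg(\omega')^q\dd\Pi_N+o(1).
\]
\end{lemma}

\begin{proof}
We have $|r\omega-r'\omega'|^2=(r-r')^2+rr'|\omega-\omega'|^2$. Let $J_0\ge J$ be the kernel obtained by dropping $(r-r')^2$. Integrating in $r$ and $r'$, the $J_0$-energy of $F_g$ is $c_N\int g(\omega)^qg(\omega')^q\dd\Pi_N^0$, where $\Pi^0_N$ has density proportional to $|\omega-\omega'|^{-\alpha}$. By Laplace's method, $\omega\cdot\omega'\to\rho$ under $\Pi_N^0$. Under the normalized measure $J_0\dd x\dd y$ on $F_M\times F_M$, the difference $r-r'$ is bounded in probability, so $J/J_0\to1$ in probability. Taking $g=1$ shows that $c_N\to1$. This proves the lemma for $\Pi_N^0$.

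By the Funk--Hecke formula and Laplace's integral for Legendre polynomials, the operator defined by $\Pi_N$ acts on spherical harmonics of degree $l$ as multiplication by $\EE(t+i\xi\sqrt{1-t^2})^l$. Here $t=\omega\cdot\omega'$, and $\xi$ is a coordinate of an independent uniform point on the $(N-2)$-sphere. This equals $\rho^l+o(1)$, uniformly in $l$. So any two such operators differ by $o(1)$ in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
(i) Let $g(\omega):=c_NG(\sqrt N\omega_1,\dots,\sqrt N\omega_k)$, where $c_N\to1$ adjusts the volume. Then
\[
\p(F_g)=\int g^{1-1/N}\sqrt{1+N^{-2}|\nabla_{\mathbb S}\log g|^2}\dd\omega .
\]
The claim follows from Taylor's formula, Lemma~\ref{star}, and the convergence of $\sqrt N(\omega_1,\dots,\omega_k)$ to a standard Gaussian vector.

(ii) Fix $\e\in(0,1)$. It suffices to construct $G_N$ with errors $O(\e)+o(1)$, and with an entropy bound independent of $\e$. We write $E=E_N$ and assume that its barycenter is $0$.

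\step1 Proposition~\ref{moment} and $\int_B(N-|x|)\le1$ give $\int_E(|x|-N)_+\le C$. So there is $M\in[1,e^{C/\e}]$ such that $\eta:=|E\setminus B_{N+M}|\le\e/M$. Put $B':=B_{N+M}$ and $F:=E\cap B'$. By submodularity and the isoperimetric inequality,
\[
\p(E)-\p(F)\ge\p(E\cup B')-\p(B')\ge\eta\bigl(1-(M+C)/N\bigr).
\]
Hence $\en_N(F)\le\en_N(E)+C\e$ and $N(\p(F)-|F|)\le C$.

\step2 On the ray of direction $\omega$ use the coordinate $b=(r/N)^{N-1}$, and set
\[
g(\omega):=\int\chi_F\dd b\le e^M,\qquad\mathcal D:=N\Bigl(\p(F)-\int g\dd\omega\Bigr).
\]
Since $\int g\dd\omega=(N-1)\int_F|x|^{-1}$, we have $\mathcal D\le C_\e$. On a.e.\ ray, let $(b_0,b_1)$ be the outermost interval of $F$, with $b_0=b_1=0$ if there is none. Then $b_1-b_0\le g\le b_1$. The radial part of the perimeter gives $\p(F)\ge\int(b_0+b_1)\dd\omega$. Thus $\int b_0\dd\omega\le C_\e/N$, and so $|F\triangle F_g|\to0$.

The function $N((N-1)/|x|-1)$ is bounded in $L^2(B')$ by $C_\e$. Its integrals over $F$ and $F_g$ therefore differ by $o(1)$, that is,
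\[
N\Bigl(\int g\dd\omega-|F|\Bigr)=-\int g\log g\dd\omega+o(1).
\]
Likewise $\int g\log_+g\dd\omega\le\int_{F_g}(1+(|x|-N)_+)\le C+o(1)$. Define $G(X):=g(X/|X|)$ on $\R^N$. Apply \eqref{basic}, and Lemma~\ref{star} with $\Pi_N$ the law of the directions of two $\rho$-correlated Gaussian vectors. We obtain
\begin{equation}\label{almost}
\en_N(F)=\mathcal D-\int G\log G\dd\gamma+\frac1\theta\int(G^qU_{2S}G^q-G)\dd\gamma+o(1).
\end{equation}

\step3 Let $\xi$ be a smooth tangent field on $\mathbb S$ with $|\xi|<1$. The divergence theorem on $F$, applied to the unit field $\sqrt{1-|\xi|^2}\,\omega+\xi$, gives
\[
\p(F)\ge\int g\Bigl(\sqrt{1-|\xi|^2}+\frac{\dv_{\mathbb S}\xi}{N-1}\Bigr)\dd\omega .
\]
Given a smooth field $\beta$ on $\R^N$, bounded with its derivatives, let $\xi(\omega)$ be the tangential part of $(1-1/N)\,\EE[\beta(|X|\omega)/|X|]$. Then $N|\xi|^2\le(1+C/N)\EE|\beta(|X|\omega)|^2$, and we find
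\begin{equation}\label{dual}
\int G\bigl(\dv\beta-X\cdot\beta-\tfrac12|\beta|^2\bigr)\dd\gamma\le\mathcal D+\frac{C(\e,\|\beta\|_\infty)}N .
\end{equation}
In particular, the Gaussian total variation of $G$ is at most $C_\e$. By \cite{Led}, the function $G_\tau:=U_\tau G+\tau\in\G$ satisfies $\|G_\tau-G\|_{L^1(\gamma)}\le C_\e\sqrt\tau$ for $\tau\le1$. Moreover $|\nabla\log G_\tau|\le C(\e,\tau)$. Choosing $\beta=-e^{-\tau}U_\tau\nabla\log G_\tau$ in \eqref{dual} and using Jensen's inequality, we get
\[
\int\frac{|\nabla G_\tau|^2}{2G_\tau}\dd\gamma\le\mathcal D+o(1).
\]
The other terms in \eqref{almost}, the mass and $\int G\log_+G\dd\gamma$ are uniformly continuous in $L^1(\gamma)$ on functions bounded by $e^M+1$, independently of $N$. So we may take $G_N:=G_\tau$, with $\tau$ small depending on $\e$.
\end{proof}

\section{Analysis of the Gaussian functional}\label{s6}

In this section constants are independent of $\theta\le1/100$ and of the dimension. For a probability density $G$ with respect to $\gamma$, set
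\[
\delta(G):=\int\Bigl(\frac{|\nabla G|^2}{2G}-G\log G\Bigr)\dd\gamma,\qquad\bar\delta(G):=-\frac1\theta\log\int G^qU_{2S}G^q\dd\gamma .
\]
These are nonnegative by the inequalities of Gross and Nelson \cite{Gro}, and additive under tensor products. For $m>0$,
\begin{equation}\label{split}
\en(mG)=m\bigl[\delta-\bar\delta+\Theta(\log m-\bar\delta)\bigr],\qquad\Theta(\ell):=\frac{e^{\theta\ell}-1}\theta-\ell\ge c\,\theta\min\{\ell^2,|\ell|\}.
\end{equation}
If $G=e^h\in\G$, we also put
\[
\nu:=G\gamma,\qquad z:=\nabla h,\qquad w:=Lh+\tfrac12|z|^2+h,\qquad V:=\Var_\nu w,\qquad\kappa:=\int|\nabla z|^2\dd\nu .
\]
The operator $L_\nu:=L+z\cdot\nabla$ is symmetric in $L^2(\nu)$, and direct computations give
\begin{equation}\label{w}
\int w\dd\nu=-\delta,\qquad\nabla w=L_\nu z .
\end{equation}

\begin{lemma}\label{flow}
Let $G\in\G$ be a probability density. For $s\in[0,S]$ let $p:=1+\rho e^{2s}$, and let $G_s$ be the probability density proportional to $(U_sG^q)^p$. Then $\bar\delta(G)\le\delta(G)$, and for some $s\in[0,S/2]$
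\[
\theta V(G_s)+\theta^2\kappa(G_s)+|\delta(G_s)-\bar\delta(G)|\le C\bigl(\delta(G)-\bar\delta(G)\bigr).
\]
\end{lemma}

\begin{proof}
We have $p(0)=1/q$ and $p(S)=2$. The function $a:=2/p-1=\tanh(S-s)$ decreases from $\theta$ to $0$. Gross's computation gives $\frac{\mathrm d}{\mathrm ds}\log\|U_sG^q\|_p=\frac12a'\delta(G_s)$. Hence $\bar\delta(G)=-\theta^{-1}\int_0^Sa'\delta(G_s)\dd s$. The function $h=\log G_s$ satisfies
\[
\partial_sh=Lh+\frac{|z|^2}p+\frac{p'}ph+c(s)=(1-a)w+a\frac{LG_s}{G_s}+c(s).
\]
The first variation of $\delta$ among probability densities is $-w$. By \eqref{w}, $\int w\,LG_s\dd\gamma=-\int\nabla w\cdot z\dd\nu=\kappa$. Therefore $\frac{\mathrm d}{\mathrm ds}\delta(G_s)=-(1-a)V-a\kappa$, and an integration by parts gives
\[
\delta(G)-\bar\delta(G)=\frac1\theta\int_0^Sa\bigl[(1-a)V+a\kappa\bigr]\dd s .
\]
The conclusion follows, since $a\ge\theta/2$ on $[0,S/2]$ and $S\ge\theta$.
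\end{proof}

\begin{lemma}\label{quant}
Let $G_j\in\G$ be probability densities, in any dimensions, such that $\delta(G_j)\to\delta_0<\infty$ and $\sqrt{V(G_j)}\,(1+\kappa(G_j))\to0$. Then $e^{\delta_0}\in\N$. If the $G_j$ are uniformly integrable, then $\delta_0=0$.
\end{lemma}

\begin{proof}
We mostly omit the index $j$. For a bounded Lipschitz function $\zeta$ with $p:=\int\zeta^2\dd\nu>0$, an integration by parts gives
\begin{equation}\label{IMS}
0\le p\,\delta(\zeta^2G/p)=-\int\zeta^2w\dd\nu+2\int|\nabla\zeta|^2\dd\nu-\int\zeta^2\log\frac{\zeta^2}p\dd\nu .
\end{equation}

\step1 For every point $b$ and every $\Lambda\ge1$,
\begin{equation}\label{local}
\int_{\{|z-b|\le\Lambda\}}|\nabla z|^2\dd\nu\le C\Lambda\sqrt{V(1+\kappa)} .
\end{equation}
Indeed, let $\xi:=(z-b)/\sqrt{1+|z-b|^2/\Lambda^2}$. Then $\nabla z:\nabla\xi\ge0$ everywhere, and $\nabla z:\nabla\xi\ge c|\nabla z|^2$ on $\{|z-b|\le\Lambda\}$. With $\dv_\nu\xi:=\dv\xi+(z-X)\cdot\xi$, \eqref{w} gives $\int\nabla z:\nabla\xi\dd\nu=\int(w+\delta)\dv_\nu\xi\dd\nu$. Now use the Cauchy--Schwarz inequality and
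\[
\int(\dv_\nu\xi)^2\dd\nu=\int\bigl(|\xi|^2-\xi\cdot\nabla z\,\xi+\operatorname{tr}(\nabla\xi\nabla\xi)\bigr)\dd\nu\le3\Lambda^2(1+\kappa).
\]

\step2 Let $Z$ be a bounded Lipschitz map into a Euclidean space, with $\int|\nabla Z|^2\dd\nu\le\Lambda^2$. We claim that, for every $\eta>0$, at most $C_\eta$ balls of radius $C_\eta\Lambda$ carry all but $\eta$ of the law of $Z$ under $\nu$. Here $C_\eta$ depends only on $\eta$ and $\sup_j\delta(G_j)$.

Let $\zeta_y^2:=f_Z(y)$, where $f_Z$ is the Gaussian density with mean $Z$ and covariance $\Lambda^2\mathrm{Id}$, and let $\bar f:=\EE f_Z$. Integrating \eqref{IMS} in $y$ gives $\mathsf I:=\EE\int f_Z\log(f_Z/\bar f)\le\delta+1/2$. We use an argument from \cite{HO}. With $r:=\EE\sqrt{f_Z}$, Jensen's inequality gives
\[
-\mathsf I=\EE\int f_Z\log\frac{\bar f}{r\sqrt{f_Z}}+\EE\int f_Z\log\frac r{\sqrt{f_Z}}\le0+\EE\log\EE'e^{-|Z-Z'|^2/8\Lambda^2},
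\]
where $Z'$ is an independent copy of $Z$. By Markov's inequality, outside an event of probability $\eta$, the ball of radius $C_\eta\Lambda$ centered at $Z$ has probability at least $1/C_\eta$. A maximal disjoint family of such balls, with radii doubled, proves the claim.

\step3 Apply Step 2 to $Z=z$ and $\Lambda^2=1+\kappa$. We obtain boundedly many balls, with centers $b_i$ and radius $\Lambda':=C_\eta\sqrt{1+\kappa}$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let
\[
Z:=\bigl(\chi(|z-b_i|/\Lambda')(z-b_i)\bigr)_i .
\]
By \eqref{local}, $\int|\nabla Z|^2\dd\nu\to0$. The $i$-th component of $Z$ equals $z-b_i$ when $z$ lies in the $i$-th ball. Applying Step 2 to $Z$, we conclude that boundedly many balls with radii tending to $0$ carry all but $2\eta$ of the law of $z$.

\step4 Take limits in $j$ along a fixed nonprincipal ultrafilter. For a sequence of points $b=(b_j)$ let $p(b):=\lim_{r\to0}\lim_j\nu(|z-b_j|\le r)$. Call $b$ an atom if $p(b)>0$, and identify atoms whose distance tends to $0$. By Step 3, the masses $p(b)$ of the atoms add up to $1$.

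Given an atom, use \eqref{IMS} with $\zeta=\chi(|z-b_j|/r)$, and let $j\to\infty$ and then $r\to0$. By \eqref{local}, $\int|\nabla\zeta|^2\dd\nu\to0$. So the right side tends to $p(b)(\delta_0+\log p(b))$. The Fisher information of $\zeta^2\nu/p$ relative to the translated Gaussian $\gamma_{b_j}$ is at most $Cr^2+o(1)$. The deficit $\delta$ is unchanged if $\gamma$ is replaced by a translate, so it is at most half of this information, and the left side tends to $0$. Thus every atom has mass $e^{-\delta_0}$, and their number is $e^{\delta_0}$.

By the inequalities of Gross and Pinsker, $\zeta^2\nu/p$ is within $Cr+o(1)$ of $\gamma_{b_j}$ in total variation. For two distinct atoms $b,b'$ and small $r$ these localized measures are mutually singular, which forces $|b_j-b_j'|\to\infty$. We may assume that $|b_j|\to\infty$. Then $\nu$ gives mass at least $p(b)/2$ to half-spaces whose $\gamma$-measure tends to $0$, and the $G_j$ are not uniformly integrable.
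\end{proof}

\begin{proposition}\label{low}
We have $\en\ge0$ on $\G$. Let $G_j\in\G$ be probability densities, and let $m_j\to m\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $\theta$ is fixed, $\en(m_jG_j)\to0$ and the $G_j$ are uniformly integrable, then $m=1$.
\item[(ii)] If $\theta=\theta_j\to0$ and $\en(m_jG_j)\le C\theta_j^{9/5}$, then $m\in\N$ and $\bar\delta(G_j)\to\log m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Positivity follows from \eqref{split} and Lemma~\ref{flow}. In both cases \eqref{split} gives $\bar\delta(G_j)\to\log m$, and the densities $(G_j)_s$ chosen in Lemma~\ref{flow} have $\delta\to\log m$. In case (i) they satisfy $V+\kappa\to0$. In case (ii) they satisfy $V\le C\theta^{4/5}$ and $\kappa\le C\theta^{-1/5}$. So Lemma~\ref{quant} applies.

In case (i) the $(G_j)_s$ are uniformly integrable. To see this, write $G_j^q$ as a bounded function plus a function small in $L^{1/q}$, and apply Nelson's inequality $\|U_sf\|_p\le\|f\|_{1/q}$. The normalizing norm $\|U_sG_j^q\|_p$ is at least $e^{-\theta\bar\delta/2}$.
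\end{proof}

The last ingredient, proved in the Appendix, is a function with two bumps that behaves like slightly less than two drops and has very little excess energy.

\begin{lemma}\label{dimer}
For small $\theta$, let $T>1$ solve $Te^{-T}=\theta$. There is a probability density $G\in\G$ on $\R$ with
\[
2-C\theta\le e^{\delta(G)}\le2-c\,\theta/\sqrt T,\qquad\delta(G)-\bar\delta(G)\le C\theta^3T^C .
\]
\end{lemma}

\section{Existence and nonexistence of minimizers}\label{s7}

\begin{proof}[Proof of Theorem~\ref{nonex}]
Otherwise there are minimizers $E_N$, along a sequence $N\to\infty$, with $|E_N|\to n$. Comparison with $n$ equal balls moving apart gives $\en_N(E_N)\le o(1)$. Theorem~\ref{limit}(ii) provides uniformly integrable $G_N\in\G$ with masses tending to $n$ and $\en(G_N)\to0$. By Proposition~\ref{low}(i), $n=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ex}]
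Let $\mu:=\theta^{9/5}$. For $n\in\N$ define the least cost per drop
\[
c_n:=\inf\Bigl\{\frac{\en(G)+\mu m}n:\ G\in\G\text{ has mass }m,\ |m-n|\le\tfrac12\Bigr\}>0 ,
\]
and let $c_0:=\min_{|\ell|\le1}A(\ell)$, where $A(\ell):=e^\ell(\mu+\Theta(\ell))$. Then $\mu/e\le c_0\le\mu$, and a minimum point $\ell_0$ tends to $0$ with $\theta$. By \eqref{split}, for a probability density $G$,
\begin{equation}\label{cost}
\en(mG)+\mu m=e^{\bar\delta}\bigl[A(\ell)+e^\ell(\delta-\bar\delta)\bigr],\qquad m=e^{\bar\delta+\ell}.
\end{equation}

\step1 Use the density of Lemma~\ref{dimer} in \eqref{cost}, with $\ell=\ell_0$. For small $\theta$,
\[
c_2\le(1-c\,\theta/\sqrt T)\,c_0+C\theta^3T^C<c_0 .
\]
Let $n$ minimize $c_n$ over $1\le n\le K$. Then $c_n<c_0$.

\step2 Choose a probability density $G\in\G$ and $m$ with $|m-n|\le1/2$, such that $c':=(\en(mG)+\mu m)/n$ is less than $\sqrt{c_nc_0}$. Put $\ell:=\log m-\bar\delta(G)$ and $b:=e^\ell(\delta(G)-\bar\delta(G))$. By Proposition~\ref{low}(ii), $m-n\to0$ and $\ell\to0$ as $\theta\to0$.

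The function $G':=e^{2\bar\delta(G)+\ell}\,G\otimes G$ has mass $m'=m^2e^{-\ell}$, so that $m'-n^2\to0$ as $\theta\to0$. By \eqref{cost} and the additivity of $\delta$ and $\bar\delta$,
\begin{equation}\label{square}
\frac{\en(G')+\mu m'}{n^2}=\frac{e^{2\bar\delta(G)}}{n^2}\bigl(A(\ell)+2b\bigr)\le\frac{e^{2\bar\delta(G)}}{n^2}\,\frac{(A(\ell)+b)^2}{A(\ell)}\le\frac{(c')^2}{c_0}<c_n .
\end{equation}

\step3 Now fix $\theta$ small, and let $(E_i)$ be a generalized minimizer of mass $m'$ in $\R^N$. By Theorem~\ref{limit}(i), $\sum\en_N(E_i)\le\en(G')+o(1)$ as $N\to\infty$.

Exchanging volume between the $E_i$ by dilations shows that they have the same multiplier $\lambda$. Summing the second identity in \eqref{EL} over $i$ gives $\lambda\le1+C/N$. On the other hand, $\lambda\ge(1-1/N)|E_i|^{-1/N}$ for each $i$, by \eqref{basic}. So the volumes $|E_i|$ are bounded below independently of $N$, and their number is bounded.

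By Theorem~\ref{limit}(ii) and \eqref{square}, for all large $N$ there are $G_i\in\G$, with masses $m_i=|E_i|+o(1)$, such that
\begin{equation}\label{final}
\sum_i\bigl(\en(G_i)+\mu m_i\bigr)<n^2c_n\le K^2\mu .
\end{equation}
If $m_i<1/2$, then $\en(G_i)\ge c\,\theta m_i$ by \eqref{split}. So these indices carry total mass $O(\theta^{4/5})$. There are at most $2K^2+2$ other indices. By Proposition~\ref{low}(ii), each of their masses is as close as we wish to an integer $n_i\ge1$, provided $\theta$ was chosen small enough in terms of $K$. It follows that $\sum n_i=n^2$.

If all $n_i$ were at most $K$, the left side of \eqref{final} would be at least $\sum n_ic_{n_i}\ge n^2c_n$. Hence $K+1\le n_i\le K^2$ for some $i$. The corresponding $E_i$ is a minimizer with volume in $(K,K^2+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K_1:=2$ and $K_{j+1}:=K_j^2+1$. If $\theta$ is small and $N$ is large, then $K_1,\dots,K_{k+1}\notin\M$ by Theorem~\ref{nonex}. By Theorem~\ref{ex}, $\M$ meets each of the intervals $(K_j,K_{j+1})$, $1\le j\le k$.
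\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{dimer}]
\step1 We join two Gaussians by the analogue of a Delaunay neck. Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $(-\infty,-3]$ and $\chi=0$ on $[-2,\infty)$. For $u\in[-T,0]$ put
\[
v_0(u):=\sqrt{-2u},\qquad v(u):=\sqrt{-2u-2\theta e^{-u}\chi(u)} .
\]
The function $v^2$ has a simple zero at $-T$ and is positive on $(-T,0)$. Let $u(X)$ be the even function that increases from $u(0)=-T$ to $u(X_0)=0$ according to $u'=v(u)$, and equals $-(X-X_0)^2/2$ for $X\ge X_0$. It is smooth, and $X_0=\int_{-T}^0\mathrm du/v\le CT$. The function
\[
w:=u''+\tfrac12(u')^2+u+1
\]
equals $-\theta e^{-u}\chi'(u)$ for $|X|\le X_0$, and vanishes elsewhere.

Let $g:=e^u$ and $G:=ge^{X^2/2}$. Below, integrals in $X$ are taken with respect to $\mathrm dX/\sqrt{2\pi}$. We have $\int gw=O(\theta)$ and $\int gw^2=O(\theta^2)$. We prove the estimates for $G/m$, where $m:=\int g$. Since $\log G$ is affine near $\pm\infty$, truncating it smoothly far out gives elements of $\G$ for which $\delta$ and $\bar\delta$ are arbitrarily close to those of $G/m$.

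\step2 Let $\mathcal A:=\int g\,(\frac12(u')^2-u)$. Integrating by parts,
\[
m\bigl(\delta(G/m)-\log m\bigr)=\mathcal A-m=-\int gw=O(\theta).
\]
Thus $e^{\delta(G/m)}=\mathcal A+O(\theta^2)$. Using $u$ as a variable and $\int_{-\infty}^0e^uv_0\dd u=\sqrt{\pi/2}$, we find
\[
\sqrt{\frac\pi2}\,(\mathcal A-2)=\int_{-T}^0e^u\frac{(v_0-v)^2}{2v}\dd u-\int_{-\infty}^{-T}e^uv_0\dd u .
\]
Put $u=t-T$. Then $v/v_0\to y(t):=\sqrt{1-e^{-t}}$ as $T\to\infty$, and $(v/v_0)^2\ge1-(1+t/2)e^{-t}$. By dominated convergence, the right side divided by $e^{-T}\sqrt{2T}$ tends to
\[
\int_0^\infty e^t\frac{(1-y)^2}{2y}\dd t-1=\int_0^1\frac{\mathrm dy}{(1+y)^2}-1=-\frac12 .
\]
Since $e^{-T}\sqrt T=\theta/\sqrt T$, the bounds on $e^\delta$ follow.

\step3 Keep $g$ fixed. For $\vartheta\in[0,1/2]$, let $q,\rho,S$ be computed from $\vartheta$ in place of $\theta$. Mehler's formula gives
\[
F(\vartheta):=\int G^qU_{2S}G^q\dd\gamma=e^S\int g^q\,e^{\sinh(2S)\Delta}g^q .
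\]
On $[0,X_0]$, the derivatives of $u$ are polynomials in $v$ and in the quantities $\theta e^{-u}\chi^{(j)}(u)$, all of which are $O(T)$. Hence $F$ is smooth and $|F^{(4)}|\le CT^C$. We have $S=\vartheta+O(\vartheta^3)$ and $(2\Delta+1+u)\sqrt g=w\sqrt g$. Taylor's formula therefore reads
\[
F(\vartheta)=m+\vartheta\int gw+\frac{\vartheta^2}2\int gw^2+\vartheta^3\int g\,Q+O(\vartheta^4T^C).
\]
Here $Q$ is a universal polynomial in $u$ and its derivatives, invariant under $X\mapsto-X$. For $u=-X^2/2$ we have $F\equiv1$, so $\int gQ=0$ in that case.

Compare the half-line $X>0$ with this Gaussian. The decreasing parts coincide. On the increasing parts use $u$ as a variable, and let $Q_0$ be the value of $Q$ for the Gaussian. Since $|v-v_0|\le C\theta e^{-u}$, and $v_0\ge2$ wherever $v\ne v_0$, we have $e^u|Q/v-Q_0/v_0|\le C\theta T^C/v$ on $(-T,0)$. The Gaussian tail $u<-T$ contributes $O(T^Ce^{-T})$. Hence $\int gQ=O(\theta T^C)$, and
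\[
\en(G)=\mathcal A-m+\frac{F(\theta)-m}\theta=O(\theta^3T^C).
\]
By \eqref{split}, the same bound holds for $\delta-\bar\delta$.
\end{proof}

\end{document}
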